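# The Baum–Connes conjecture fails for a closed aspherical manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed aspherical manifold whose fundamental group violates the Baum–Connes conjecture without coefficients: the assembly map is neither rationally injective nor rationally surjective. We also construct a finite aspherical complex whose fundamental group violates the coarse Novikov conjecture and the injectivity half of the rough Baum–Connes conjecture. One ingredient is a relative form of Sapir's aspherical embedding theorem.

## 1. Introduction

For a torsion-free group $\Gamma$, the Baum–Connes conjecture asserts that
$$\mu\colon K_*(B\Gamma)\to K_*(C_r^*\Gamma)$$
is an isomorphism. Its rational injectivity is the reduced strong Novikov conjecture. There are also the coarse and rough assembly maps
$$KX_*(\Gamma)\to K_*(C^*|\Gamma|),\qquad \varinjlim_d K^u_*(P_d|\Gamma|)\to K_*(C_u^*|\Gamma|).$$
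The coarse Novikov conjecture says that the first is injective. The rough Baum–Connes conjecture [E, §2.5] says that the second is bijective. The central geometric case of all three conjectures is that of a finite $B\Gamma$.

**Previous results.** Higson, Lafforgue and Skandalis [HLS] disproved the Baum–Connes conjecture *with coefficients*. Sapir [S] transferred that failure to closed aspherical manifolds.

In 2026 OpenAI [OA] disproved the conjecture without coefficients. They gave a finitely generated torsion-free group with non-injective assembly, a counterexample to the Kadison–Kaplansky conjecture, and a projection of irrational trace; see also [Pr]. Their non-injective example is not shown to be finitely presented [W, §9.4.2]. As I recall, the same release refutes the coarse Novikov conjecture for a disjoint union of finite graphs.

I know of no earlier coefficient-free counterexample with finite $B\Gamma$, and of no earlier group whose coarse or rough assembly map fails to be injective.

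**Theorem A.**

1. *There is a closed smooth aspherical manifold for whose fundamental group $\mu\otimes\mathbb Q$ is neither injective nor surjective.*
2. *There is a group $\Gamma$ with finite $B\Gamma$ for which $\mu\otimes\mathbb Q$ is neither injective nor surjective, and for which the coarse and rough assembly maps are not rationally injective.*

Finiteness comes from the following extension of Sapir's theorem, which treats two-dimensional complexes.

**Theorem B.** *Let $K_0$ be a finite connected CW complex. Suppose that attaching $2$-cells along a computable sequence of loops gives an aspherical complex $K$. Then one can attach finitely many cells of dimension at most $2$ to $K_0$ to obtain an aspherical complex $K_1$, such that $K_0\subset K_1$ induces an embedding $\pi_1K\to\pi_1K_1$.*

The dimensions in Theorem A are very large. No claim is made about the classical Novikov conjecture or about maximal group algebras.

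**Outline and credit.** We start with a nilpotent lattice $A$. The index of its fundamental class can be represented at every large scale, so an Eilenberg swindle kills it on $\ell^2(A\times\mathbb N)$ (§3). We approximate the swindle by operators on an $A$-cover of a chain of expanders (§§4–5). These operators depend only on a finite labelling and have small norm on trees. Small cancellation then transfers the swindle to a reduced group algebra (§§6–7).

The use of constant vectors on expanders comes from [HLS]. Graphical small cancellation is due to Gromov; we adapt arguments from [G] and the systolic nerve of Wise and Osajda–Prytuła [OP]. Section 2 combines Higman's rope trick with a variant of Sapir's auxiliary group. As far as I recall, [OA] also uses graphical presentations and nilpotent covers. No result of [OA] is used here.

## 2. Proof of Theorem B

We use [S, Theorem 1.1]: *a finitely generated group with a recursive aspherical presentation embeds in a group with a finite aspherical presentation.*

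Let $G=\pi_1K$, and let the cells $e_i$ be attached along words $r_i$ in finitely many generators of $\pi_1K_0$.

**Step 1: generators.** For each generator or inverse generator $\sigma$, wedge three new circles $f_1,f_2,f_3$ onto $K_0$. Put $f_1,f_2,f_3,(f_1f_2f_3)^{-1}\sigma$ into a set $S$. This replaces $G$ by its free product with a free group, and each $r_i$ becomes a positive word in $S$. Any three elements of $S$ are freely independent, as one sees by projecting to the free factor. So the Cayley graph of $(G,S)$ has no cycle of length at most $3$.

**Step 2: an auxiliary group.** Let $z,z'$ range over $\{z_1,z_2\}$ and let $s$ range over $S$. Add generators $z,a_s,b_{s,z}$ and $2$-cells
$$s=a_sU_s,\qquad za_s=a_sb_{s,z}U_{s,z},\qquad z'b_{s,z}=b_{s,z}U_{s,z,z'}. \tag{1}$$
The $U$'s are positive words in $z_1,z_2$ of a common length $\ell\ge1000$, chosen so that no word of length $\lceil\ell/100\rceil$ occurs in two places among them. Call the resulting complexes $\hat K_0\subset\hat K$, and put $\hat G=\pi_1\hat K$.

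*Claim. The complex $\hat K$ is aspherical and $G$ embeds in $\hat G$. The subgroups $F_1=\langle a_s,b_{s,z}\rangle$ and $F_2=\langle z_1,z_2\rangle$ are free on these generators.*

Sending $a_s\mapsto s$ and the other new generators to $1$ retracts $\hat G$ onto $G$. In the corresponding $G$-cover of $\hat K$, collapse the contractible preimage of $K$. This gives a presentation of the kernel $G'$. It has one copy of each new generator and relator for each $g\in G$, with the letters $s$ deleted. It satisfies $C'(1/6)$ and has no proper powers or repeated relators, so it is aspherical [LS].

A nontrivial reduced word in the $a$'s and $b$'s cannot contain half a relator. Greendlinger's lemma therefore shows that $F_1$ is free.

For $F_2$, let $Z_g$ be the abstract free group on the copies of $z_1,z_2$ at $g$. Use the first two relations in (1) to eliminate the $a$'s and $b$'s. The copy of $b_{s,z}$ at $gs$ becomes $pzp'$, with $z\in Z_g$ and $p,p'\in Z_{gs}$.

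The remaining relations belonging to the edge $(g,gs)$ define a group generated by $Z_g$ and $Z_{gs}$. This group is a multiple ascending HNN extension of $Z_{gs}$, with stable letters $b_{s,z}$. Killing $Z_{gs}$ retracts it onto $Z_g$. Hence $Z_g$ and $Z_{gs}$ embed in it with trivial intersection.

Thus $G'$ is the colimit of a simple complex of groups over the cone on the Cayley graph, with trivial group at the apex. Give the cone one Euclidean square for each edge. The vertex links in the local developments are the Cayley graph and simple bipartite graphs, so they have girth at least $4$. The complex is nonpositively curved, and its local groups embed [BH, II.12.28]. This proves the claim.

**Step 3: splitting the relators.** Let $v$ be a positive word in $z_1,z_2$. The third relation gives $vb_{s,z}=b_{s,z}v'$, with $v'$ again such a word. Induction on $|v|$ then gives $va_s=a_s\beta v''$, with $\beta$ positive in the $b$'s and $v''$ positive in the $z$'s. Hence we can compute words $u_i$ in the $a$'s and $b$'s, and $v_i$ in the $z$'s, with
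$$r_i=u_iv_i\quad\text{in }\pi_1\hat K_0 .$$

**Step 4: cancelling the cells.** Take two further free groups $F',F''$ of rank two. Let $c_i\in F'$ and $d_i\in F''$ be the freely independent words $x^iyx^i$ in their respective bases. Wedge the two roses onto $\hat K$ and attach cells $e_i^1$ imposing $c_iu_i=d_i$. The result is aspherical, and its group is the amalgam
$$G^\sharp=(\hat G*F')*_{\{c_iu_i=d_i\}}F''.$$
Homotope the attaching map of $e_i$ across $\hat K_0\cup e_i^1$. This replaces $e_i$ by a cell $e_i^2$ imposing $c_iv_i^{-1}=d_i$.

For $k=1,2$, let $\Delta_k$ be the subcomplex formed by the generators of $F_k,F',F''$ and the cells $e_i^k$. It is a recursive aspherical presentation of an amalgam of $F_k*F'$ with $F''$. This group embeds in $G^\sharp$ by normal forms, because $F_k*F'$ contains the amalgamated subgroup.

Sapir's theorem gives $\pi_1$-injective cellular maps from $\Delta_1$ and $\Delta_2$ to finite aspherical $2$-complexes. Attach both mapping cylinders. Gluing aspherical complexes along $\pi_1$-injective aspherical subcomplexes preserves asphericity and embeds their groups. Finally, collapse each $e_i^k\times[0,1]$ through its free face $e_i^k$. Only finitely many cells remain, and they form $K_1$. ∎

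## 3. The nilpotent group and the swindle

A *levelled graph* has an integer level, at least $100$, at each vertex. Adjacent levels differ by at most one, and no vertex of level $j$ lies on a cycle of length at most $j/20$.

A reduced path is *short* if its length is at most ten times its lowest level. A *chain* is a concatenation of at most twelve short paths. Levels along a short path vary by a factor of at most $11$. So a chain with lowest level $j$ has length at most $C_1j$, for an absolute constant $C_1$.

A *voltage assignment* gives each oriented edge a group element, with inverse elements on inverse edges. The voltage of a path is the product along it.

**Lemma 3.1.** *There is an absolute constant $c$ such that every closed chain that is not null-homotopic has nontrivial voltage for some assignment in the unitriangular group $UT_c(\mathbb Z)$.*

*Proof.* Let $j$ be the lowest level. Cut the chain into at most $C$ reduced segments of length at most $j/40$, with $C$ absolute. Each segment is embedded, and any two have empty or connected intersection. Their union therefore has rank at most $C^2$, and each edge is crossed at most $C$ times.

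The chain is thus a nontrivial word of length at most $C^3$ in the edges outside a spanning tree. Up to renaming letters there are finitely many such words. Free groups are residually unitriangular over $\mathbb Z$, so none of these words is a law of $UT_c(\mathbb Z)$ for large $c$. ∎

Fix such a $c\equiv3\pmod 4$. Put
$$A=UT_c(\mathbb Z),\qquad N=UT_c(\mathbb R),\qquad M=A\backslash N.$$
The manifold $M$ is parallelizable, of odd dimension $n\ge3$. Let $[M]\in K_1(M)$ be its Dirac class. All group algebras will act by right translations.

Let $\delta_t$ be the automorphism of $N$ that multiplies the $(a,b)$ entry by $t^{b-a}$. For a matrix-valued $h\in C_c(N)$, let $h^{(s)}$ be its $L^1$-normalized dilate by $\delta_{2^s}$. Let $h_s$ be the restriction of $h^{(s)}$ to $A$. Then $\|h_s\|_1=O(1)$ and $\|h_s\|_2^2=O(2^{-s})$.

For a rational coordinate box $Q\subset N$, let $\nu_Q$ be its normalized indicator function. Let $\nu_{Q,s}$ be the uniform probability measure on $A\cap\delta_{2^s}Q$. The convolutions $\nu_Q^*\nu_{Q'}$ span a subspace $\mathcal D\subset C_c(N)$ that is dense in $C^*(N)$. Riemann sums give
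$$\|\nu_{Q,s}^*\nu_{Q',s}-(\nu_Q^*\nu_{Q'})_s\|_1\to0\qquad(s\to\infty). \tag{2}$$

Choose $f\in M_r(\mathcal D)$ such that $1+f$ is invertible and represents the index in $K_1(C^*N)$ of the left-invariant Dirac operator.

**Lemma 3.2.** *If $1+h$ is invertible over $C^*(N)$, then $1+h_s$ is invertible for large $s$, with bounded inverse. This is uniform over compact finite-dimensional families of such $h$. Moreover, $[1+f_s]=\mu[M]$ in $K_1(C_r^*A)$ for large $s$.*

*Proof.* Let $\Omega$ be a bounded fundamental domain, so that $L^2(N)=\ell^2(A)\otimes L^2(\Omega)$. Convolution defines a homomorphism $C^*(N)\to C_r^*(A)\otimes\mathcal K$. It carries the Dirac index to the $A$-equivariant index of the same operator, which is $\mu[M]$ by [R].

The image of $h^{(s)}$ has kernel $h^{(s)}(\omega^{-1}a\omega')$, for $a\in A$ and $\omega,\omega'\in\Omega$. The sets $\delta_{2^{-s}}\Omega$ shrink to the identity. By uniform continuity, this image differs in norm by $o(1)$ from $h_s\otimes p$, where $p$ projects onto the constants. Dilations are automorphisms homotopic to the identity, so all the assertions follow. ∎

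Given integers $L\ge1$ and $j_0$, consider operators on $\ell^2(A\times\{j\ge j_0\})\otimes\mathbb C^{2r}$ as matrices indexed by levels $j$. Let $\mathcal C\subset M_{2r}(\mathcal D)$. An operator is *basic* if, for some $h\in\mathcal C$ and $0\le s\le L$, its nonzero entries have one of these forms:

- $h_{s+Lj}$ in position $(j,j)$ for every $j$;
- $h_{s+Lj}$ in position $(j,j+1)$ for every $j$;
- $h_{s+Lj}$ in position $(j+1,j)$ for every $j$;
- $h_{Lj_0}$ in position $(j_0,j_0)$ only.

An *admissible* operator is a sum of at most five basic ones.

**Proposition 3.3.** *There are a compact finite-dimensional set $\mathcal C$ and a constant $C_0$, both independent of $L$, with the following property. For large $j_0$ there is a path $b_\theta$ of admissible operators with $\|(1+b_\theta)^{-1}\|\le C_0$, such that $b_0=0$ and $b_1$ has the single entry $f_{Lj_0}\oplus0$ at $(j_0,j_0)$.*

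*Proof.* Choose $f'\in M_r(\mathcal D)$ with $1+f'$ close to $(1+f)^{-1}$. Whitehead's lemma and density give a piecewise linear path $F$ in $M_{2r}(\mathcal D)$ from $0$ to $f\oplus f'$, with $1+F$ invertible. Similarly, there is such a path $F'$ in $M_r(\mathcal D)$ from $f'$ to $(f')^{(1)}$. Proceed in three stages.

1. On each level $j$, follow $F_{Lj}$.
2. For $s=0,\dots,L-1$ in turn, move the second summand along $F'_{s+Lj}$. It ends at $f'_{L(j+1)}$.
3. Pair the first summand of level $j+1$ with the second summand of level $j$. On each pair, follow $F_{L(j+1)}$ backwards.

Only the first summand of level $j_0$ remains. The last stage uses the four blocks of $F$ and the correction $f-F_{11}$ at $(j_0,j_0)$. Let $\mathcal C$ consist of all the blocks used. Lemma 3.2 bounds the inverses. ∎

Fix a finite set of boxes whose convolutions span a space containing the entries of every element of $\mathcal C$.

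## 4. A labelled chain of expanders

Let $q$ be a large prime. Put $\mathbb F=\mathbb F_q$, $C_2=3C_1$ and $L=\lceil10C_2\log_2q\rceil$. From now on, $o(1)$ denotes a quantity that tends to zero as $q\to\infty$, uniformly over all levels, provided $j_0$ is large enough in terms of $q$.

A *type* $\tau$ consists of one of the fixed boxes $Q$, an integer $0\le s\le L$, and one of the words *flat*, *rising*, *bottom*. There are $O(\log q)$ types. Choose disjoint sets $I_\tau\subset\mathbb F$ of a common size $d\asymp q/\log q$. Write $j'=j+1$ for rising types and $j'=j$ for the others. Put
$$m_\tau=d\,q^{-(j'-j)/4}.$$

### The construction

Choose disjoint $D_0,D_1\subset\mathbb F\setminus\{0\}$ of sizes $\lfloor q^{1/4}\rfloor$ and $\lfloor q^{3/4}\rfloor$. For $j=2m+\epsilon$ with $\epsilon\in\{0,1\}$, let
$$\Sigma_j=\{x\in\mathbb F^{\mathbb N}: x_m\in D_\epsilon,\ x_l=0\text{ for }l>m\}.$$
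We call $m$ the length of these strings. Note that $|\Sigma_j|=(1+o(1))q^{j/2-3/4}$.

For $i\in\mathbb F$, let $\alpha_i$ replace $x_l$ by $x_l+ix_{l+1}$ for every odd $l$. Let $\beta_i$ do the same for every even $l$. Both maps permute each $\Sigma_j$.

For each $i\in I_\tau$ we also choose a map
$$\Phi_i(x)_l=\varphi_{i,(x_1,\dots,x_{l-1})}(x_l),$$
where each $\varphi_{i,p}$ is a permutation of $\mathbb F$. Such a map preserves lengths of common prefixes. The permutations obey these rules.

- For flat and bottom types, $\varphi_{i,p}$ fixes $0$ and permutes each of $D_0$ and $D_1$.
- For rising types, it sends $D_0$ into $D_1$, and $D_1$ into $\mathbb F\setminus(\{0\}\cup D_0\cup D_1)$. It sends $0$ into $D_0$ if $p$ ends in $D_1$, and fixes $0$ otherwise.

In every case $\Phi_i(\Sigma_j)\subset\Sigma_{j'}$.

For each $j\ge j_0$ take two copies of $\Sigma_j$, called the *points* and the *blocks* of level $j$. Join a block $w$ to a point $v=v_i(w)$ by an edge of index $i$ when
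$$\alpha_i(v)=\Phi_i(\beta_i(w)).$$
Edges of bottom type are used only at level $j_0$. At each vertex the edges have distinct indices.

Let $B$ be the graph with vertex set $\{o\}\sqcup\mathbb F$ and an edge $(a,i)$ from $a$ to $o$ for all $a,i\in\mathbb F$. Send points to $o$, a block $w$ to $w_1$, and its edge of index $i$ to $(w_1,i)$. This is an immersion. The image of a path is its *label*. A *piece* is a reduced path whose label can also be read from a different initial vertex.

**Lemma 4.1.** *Suppose two reduced paths have the same label. Then corresponding vertices at distance at least $l$ from both ends agree in their first $l$ coordinates.*

*Proof.* Corresponding blocks agree in the first coordinate. Suppose both neighbours of a point agree with their counterparts in the first $t$ coordinates, where $t$ is odd. Then $\alpha_i(v)$ and $\alpha_i(v')$ agree in $t$ coordinates for two distinct indices $i$. Solving two linear equations shows that $v$ and $v'$ agree in $t+1$ coordinates. The same argument applies at a block when $t$ is even. Now induct. ∎

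**Lemma 4.2.** *The maps $\Phi_i$ can be chosen so that, for all $j,\tau$ and all real functions $f$ on $\Sigma_{j'}$ and $g$ on $\Sigma_j$ bounded by $1$,*
$$\big|\mathbb E_{i\in I_\tau,\,w\in\Sigma_j}\,f(v_i(w))g(w)-\mathbb Ef\,\mathbb Eg\big|\le q^{-1/10}. \tag{3}$$

*Proof.* Proceed by increasing $j=2m+\epsilon$. Assume that the action of $\Phi_i$ on the first $m-1$ coordinates is fixed. Choose the remaining data defining $\Phi_i|_{\Sigma_j}$ uniformly at random, subject to the rules.

For fixed $x\in\Sigma_j$, the tail of $\Phi_i(x)$ from coordinate $m$ onwards is within total variation $O(q^{-1/4})$ of a uniform tail in $\Sigma_{j'}$. Up to that error, the expectation of the first term in (3) is
$$\mathbb E_i\,\mathbb E_{p\in\mathbb F^{m-1}}\,f_i(\Phi_ip)g_i(p).$$
Here $f_i(p)$ is the average of $f$ over those $v$ for which $\alpha_i(v)$ has prefix $p$. The function $g_i$ is defined likewise using $\beta_i$.

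Decompose $f_i$ and $g_i$ into their means and their martingale differences $f_{i,l}$ and $g_{i,l}$, for $1\le l<m$. The map $\Phi_i$ preserves this orthogonal decomposition.

For odd $l$, the function $f_{i,l}$ is the projection of $f$ onto the span of the characters
$$\chi(v_1,\dots,v_{l-1})\,\psi(v_l+iv_{l+1}),\qquad\psi\ne1.$$
The coordinate $v_{l+1}$ is uniform on a set $R$ with $|R|\ge|D_0|$. Parseval's identity in $i$ gives
$$\sum_{i\in\mathbb F}\|f_{i,l}\|_2^2=\frac q{|R|}\|f^{[l]}\|_2^2.$$
Here $f^{[l]}$ is the projection of $f$ onto the functions of $v_1,\dots,v_{l+1}$ with mean zero in $v_l$. These projections are orthogonal for distinct odd $l$. Hence
$$\mathbb E_{i\in I_\tau}\sum_{l\text{ odd}}\|f_{i,l}\|_2^2\le\frac q{d|D_0|}.$$
The same bound holds for $g$ and even $l$. By Cauchy–Schwarz, the expectation differs from $\mathbb Ef\,\mathbb Eg$ by $O(q^{-1/8}\sqrt{\log q})$.

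Now reveal the $d|\Sigma_j|$ values $\Phi_i(x)$ one at a time. By swapping two values, each revelation changes the conditional expectation of the unnormalized sum by at most $4$. Azuma's inequality bounds the probability of a deviation $q^{-1/5}$ by
$$2\exp(-q^{-2/5}d|\Sigma_j|/32).$$
It suffices to consider $\pm1$-valued $f$ and $g$. There are at most $2^{3\sqrt q|\Sigma_j|}$ such pairs, so a union bound finishes the proof. ∎

**Proposition 4.3.** *The graph has a computable connected levelled subgraph $Y$ with these properties.*

1. *Every piece is short.*
2. *There are at most $q^{C_2j}$ chains with lowest level $j$.*
3. *Whenever type $\tau$ is used at level $j$, let $S^0_{j,\tau}$ be $m_\tau^{-1}$ times its adjacency matrix from points of level $j'$ to blocks of level $j$. Then $S^0_{j,\tau}$ is within $o(1)$ of the rank-one partial isometry between the constant unit vectors.*
4. *With $\eta=q^{-1/50}$, the degrees of type $\tau$ are at most $d$ at blocks and $2m_\tau^2/(d\eta)$ at points.*

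*Proof.* We make several deletions. Each removes a fraction $o(1)$ of every level.

*Runs of zeros.* Delete each string of length $m$ that has $x_{l+1}=\dots=x_{2l}=0$ for some $\lfloor j_0/2\rfloor\le l<m$. A surviving string of level $j$ then differs from every other surviving string within the first $j$ coordinates.

By Lemma 4.1, a vertex of level $j$ on a piece is at distance less than $j$ from an end. Levels change by at most one in any two consecutive steps. If a piece starting at level $j$ had length $4j+2$, its midpoint would have level at most $2j+1$, a contradiction. Splitting a piece at its lowest vertex proves (1).

*Short cycles.* Delete each vertex of level $j$ that lies on a cycle of length at most $j/20$. By Lemma 4.1 applied to powers of the cycle, the label of the cycle determines the vertex. So only $O(q^{j/10})$ vertices of level $j$ are lost. The graph is now levelled. Its degrees are at most $q$, which gives (2).

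*Heavy vertices.* Delete the points violating (4). By Markov's inequality this costs a fraction at most $\eta$ for each type.

Grothendieck's theorem [Pis] gives probability measures $p,p'$ such that the form in (3) is bounded by $2q^{-1/10}\|f\|_{L^2(p)}\|g\|_{L^2(p')}$. Delete the vertices whose mass exceeds $\eta^{-1}$ times the uniform mass. The total fraction lost is $O(\eta\log q)$. On the remaining vertices the form has normalized operator norm at most $2q^{-1/10}/\eta$. This proves (3).

*Small components.* The matrix $S^0_{j,\tau}$ is a direct sum over connected components. By (3), one component contains a fraction $1-o(1)$ of both sides, and the others have norm $o(1)$. Let $Y$ be the union of these large components. Those sharing a level of points or blocks overlap, so $Y$ is connected.

All choices can be made level by level by finite search. ∎

Replace $B$ by the image of $Y$.

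## 5. Voltages

Consider an edge of type $\tau=(Q,s,\cdot)$, oriented away from a block of level $j$. Give it a random voltage with law $\nu_{Q,s+Lj}$, independently for all edges.

Let $X=A\times Y$ be the resulting cover. An edge from $w$ to $v$ with voltage $a'$ lifts to edges from $(a,w)$ to $(aa',v)$. Levels, labels, pieces and chains lift to $X$. Let $S_{j,\tau}$ be the corresponding normalized adjacency operator on $X$. It is a finite matrix over $\mathbb C[A]$.

**Proposition 5.1.** *There is a computable choice of voltages such that:*

1. *every closed chain in $X$ is null-homotopic;*
2. *$\|S_{j,\tau}-S^0_{j,\tau}\otimes\nu_{Q,s+Lj}\|=o(1)$;*
3. *$X$ is connected.*

*Proof.* **Chains.** Take a closed chain in $Y$ that is not null-homotopic and has lowest level $j$. By Lemma 3.1, some off-diagonal entry of its voltage is a nonzero polynomial in the entries of the edge voltages. Its degree is less than $c$. By the Schwartz–Zippel lemma it vanishes with probability $O(2^{-Lj})$. By Proposition 4.3(2), these probabilities sum to $o(1)$.

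**Norms.** Let $E$ be the self-adjoint dilation of the difference in (2), and put $k=2j^2$. Write $\operatorname{Tr}$ for the matrix trace combined with the canonical trace of $A$. The operator $E$ is a sum of independent mean-zero edge terms, each of norm at most $2/m_\tau$. So only closed walks that use no edge exactly once contribute to $\mathbb E\operatorname{Tr}E^k$.

We count such walks from a fixed vertex. Suppose the graph traced by the walk has $V$ vertices. It has at most $k$ edges and girth greater than $j/20$. Hence each of its subgraphs has a vertex of degree at most $2$. It can therefore be oriented with out-degrees at most $2$, and it has at most $2V$ edges. At the cost of a factor $2$ for reversing the walk, assume that at least $k/2$ steps follow this orientation.

Call a step *old* if its edge was used earlier. A vertex $v$ other than the start is left at least $\deg v$ times, and at most $\deg v-1$ of these departures are not old. At each vertex select its outgoing edges and, except at the start, one edge used for an old departure.

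Call a step *cheap* if it is old and leaves its vertex along a selected edge. The number of cheap steps is at least
$$\max(V-1,\ k/2-2V)\ge k/6-1.$$
Encode a step that is not cheap by its edge and two bits, recording whether the edge is selected at each end. Encode a cheap step by one of the at most three selected edges already seen at that vertex.

The two degree bounds in Proposition 4.3(4) have product $2m_\tau^2/\eta$, and both exceed $\sqrt q$. So the number of walks is at most
$$2\cdot7^k\,(2m_\tau^2/\eta)^{k/2}\,q^{1/2-k/12}.$$
It follows that $\mathbb E\operatorname{Tr}E^k\le q^{O(j)-k/15}$. The probabilities of the events $\operatorname{Tr}E^k>q^{-k/20}$ therefore sum to $o(1)$.

Since $A$ has polynomial growth, $E^{k/2}$ is supported on $q^{O(j)}$ group elements. Cauchy–Schwarz gives $\|E\|^k\le q^{O(j)}\operatorname{Tr}E^k$. Avoiding these events thus gives (2).

**Computability.** Each bad event is decidable from finitely many voltages, and each voltage affects finitely many bad events. The sum of their probabilities is less than $1$ and has an effective tail bound. Choose the voltages one at a time, keeping the conditional expected number of bad events below $1$. This is an algorithm, and its output avoids every bad event.

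**Connectedness.** Suppose $X$ is disconnected. Then the voltages of loops lie in a normal subgroup of prime index in the nilpotent group $A$. So some character $\chi$ is trivial on them and has $|\chi(a)-1|\ge1$ for a standard generator $a$.

Evaluating $S_{j,\tau}$ at $\chi$ gives a matrix equivalent to $S^0_{j,\tau}$ by diagonal unitaries. Its norm is $1+o(1)$. But $\chi(\nu_{Q,s+Lj})=o(1)$ by summing a geometric series. This contradicts (2). ∎

## 6. The group

Attach a $2$-cell to $B$ along the label of every closed path in $X$. Let $G$ be the fundamental group of this complex, and let $\mathsf K$ be the $1$-skeleton of its universal cover. Identify the points of $\mathsf K$, meaning the vertices over $o$, with $G$.

The labelling lifts to a map $X\to\mathsf K$, equivariant for a homomorphism $A\to G$.

**Lemma 6.1.** *Let $p_1,\dots,p_t$, with $t\le5$, be paths in $X$ whose labels concatenate to a loop that is trivial in $G$. Then there are reduced paths with the same endpoints whose labels concatenate to a null-homotopic loop in $B$.*

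*Proof.* Choose paths with these endpoints and a van Kampen diagram with the fewest faces. We may take the paths reduced and the face labels nontrivial and cyclically reduced. Lift each face boundary to a closed path in $X$. Each side of an edge of the diagram then determines an edge of $Y$.

If an edge separates two distinct faces, its two edges of $Y$ are different. Otherwise we could translate one lift by $A$ and merge the faces. The same holds for an edge between a face and the exterior, since otherwise we could absorb the face into one of the $p_i$.

Suppose there is a face. Consider the tree of $2$-edge-connected components of the diagram's graph, rooted at a component meeting the boundary. Among the components containing a cycle, choose one, $\Delta$, farthest from the root.

All but at most one of the bridges at $\Delta$ lead to trees. Every leaf of such a tree is one of the $t$ corners of the boundary. So the bounded faces of $\Delta$ are faces of the diagram, and at most six vertices of $\Delta$ are corners or ends of bridges. Mark these vertices, or any one vertex if there are none. Suppress the unmarked vertices of degree two.

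The resulting arcs are pieces. If there are $V$ vertices, $E$ arcs and $F$ bounded faces, then $2E\ge3V-6$ and $V-E+F=1$. Hence $E\le3F+3\le6F$. Some face is therefore bounded by at most twelve pieces. This contradicts Proposition 5.1(1). ∎

The case $t=1$ shows that $X$ embeds in $\mathsf K$ and that $A$ embeds in $G$. Call the subgraphs $gX$, indexed by $G/A$, *copies*. They cover $\mathsf K$.

If a vertex lies in $gX$ and $g'X$ over the same vertex of $Y$, then $gA=g'A$. So every reduced path common to two different copies is a piece.

For the other values of $t$, lift the null-homotopic loop to the tree covering $B$. We obtain:

- The intersection of two copies is empty or connected.
- Three pairwise intersecting copies have a common vertex.
- In a cycle of four or five consecutively intersecting copies, two non-consecutive ones intersect.

**Proposition 6.2.** *The copies can be well-ordered with the following properties. For a copy $Z$, let $T(Z)$ be its intersection with the union of the earlier copies.*

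1. *$T(Z)$ is empty or a tree.*
2. *A reduced path in $Z$ of length at most $4$ with both ends in $T(Z)$ lies in $T(Z)$.*
3. *If $T(Z)$ has lowest level $j$ in $Z$, it has at most $q^{C_2j}$ vertices.*

*Proof.* Consider the intersection graph of the copies. It has no induced cycle of length $4$ or $5$. Its clique complex is simply connected, because the copies are connected and their loops normally generate $\pi_1\mathsf K$. Such a complex is systolic. Measuring distance from $X$, it has these standard properties [JS, §7]:

- (T) Adjacent vertices at distance $l$ have a common neighbour at distance $l-1$.
- (Q) Two distinct neighbours at distance $l-1$ of a vertex at distance $l$ are adjacent.

These need no local finiteness. Indeed, join the two vertices to $X$ by geodesics, discard the common initial part, and fill the loop with a triangulated disc. Minimize the area over all choices. Interior vertices then lie in at least six triangles, and inner vertices of the geodesics in at least three. Gauss–Bonnet forces the corners to have total curvature at least $6$, where a corner in $t$ triangles contributes $3-t$. In (T), all three corners must have $t=1$. In (Q), the two nearer vertices have $t\ge2$, so the farther one has $t=1$.

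Well-order the copies compatibly with distance from $X$. Let $Z$ be at distance $l\ge1$. Fix a neighbour $Z_1$ at distance $l-1$ and a vertex $v_0\in Z\cap Z_1$.

Let $Z'$ be an earlier copy meeting $Z$. By (T), some $Z_2$ at distance $l-1$ meets both $Z$ and $Z'$; possibly $Z_2=Z'$. By (Q), $Z_2$ meets $Z_1$. So $Z\cap Z_1\cap Z_2$ and $Z\cap Z_2\cap Z'$ are nonempty. Every vertex of $T(Z)$ is therefore joined to $v_0$ by at most three pieces inside $T(Z)$. Proposition 4.3(2) now gives (3).

A path as in (2), together with the connecting pieces, forms a closed chain. That chain is null-homotopic, so the path lies in $T(Z)$. Applied to the edges of $T(Z)$, the same argument shows that $T(Z)$ is simply connected. ∎

**Corollary 6.3.** *A classifying space for $G$ is obtained from $B\vee M$ by attaching a computable sequence of $2$-cells.*

*Proof.* The voltages give a map $Y\to M$. The double mapping cylinder of $B\leftarrow Y\to M$ has fundamental group $G$. Its universal cover is homotopy equivalent to $\mathsf K$ with a cone on each copy.

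The second homology of this simply connected $2$-complex is the kernel of $\bigoplus_ZH_1(Z)\to H_1(\mathsf K)$. In a vanishing finite sum of cycles, the last nonzero term would be supported in the tree $T(Z)$. So the kernel is zero and the cover is contractible.

Finally, collapse a computable spanning tree of $Y$. ∎

## 7. The fundamental class dies

**Theorem 7.1.** *For large $q$ and $j_0$, the image of $\mu[M]$ in $K_1(C_r^*G)$ is zero.*

We write $\ell^2(Z)$ for the functions on the points of a copy $Z$, and we suppress matrix coefficients. Let $V_j$ be the set of points of level $j$ in $Y$. Define an isometry
$$J\colon\ell^2(A\times\{j\ge j_0\})\to\ell^2(X),\qquad J\delta_{(a,j)}=|V_j|^{-1/2}\sum_{v\in V_j}\delta_{(a,v)}.$$

If $b$ is admissible, then $JbJ^*$ commutes with $A$. It therefore defines an operator $b_Z$ on each copy. Let $P_Z$ be the projection onto the points of $Z\setminus T(Z)$. These sets partition $G$. Put
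$$\Psi(b)=\bigoplus_ZP_Zb_ZP_Z\quad\text{on }\ell^2(G).$$
The map $\Psi$ is linear and contractive.

A row or column of $b_Z$ at level $j$ has squared $\ell^2$-norm $O(2^{-L(j-1)})$. Proposition 6.2(3) and the Hilbert–Schmidt bound give $\|b_Z-P_Zb_ZP_Z\|=o(1)$. Consequently,
$$1+\Psi(b_\theta)\text{ is invertible, with inverse bounded independently of }q\text{ and }\theta. \tag{4}$$

**Lemma 7.2.** *Uniformly in admissible $b$, the operator $\Psi(b)$ is within $o(1)$ of a matrix over $\mathbb C[G]$.*

*Proof.* Take matrices $\omega_{\tau\tau'}$ with $\sum\|\omega_{\tau\tau'}\|=O(1)$, which vanish when both types are rising. On any graph immersed in $B$, define an operator on functions on the points by
$$(H\xi)(v)=\sum_{v-w-v'}\frac{\omega_{\tau\tau'}}{m_\tau m_{\tau'}}\,\xi(v').$$
The sum is over reduced paths of length two, and $\tau,\tau'$ are the types of their edges. The operator $H_{\mathsf K}$ is $G$-equivariant and has finite propagation. So it is a matrix over $\mathbb C[G]$.

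Put $S_\tau=\bigoplus_jS_{j,\tau}$. On $X$ we have
$$H_X=\sum\omega_{\tau\tau'}S_\tau^*S_{\tau'}+O(1/d),$$
where the error comes from backtracking paths. By Propositions 4.3(3) and 5.1(2), $S_\tau^*S_{\tau'}$ is within $o(1)$ of $Jb'J^*$, where the entries of $b'$ are convolutions of the two box measures. Two flat types give diagonal entries. One flat and one rising type give off-diagonal entries. Two bottom types give the entry at $(j_0,j_0)$. By (2), we can therefore choose the $\omega_{\tau\tau'}$ so that
$$\|H_X-JbJ^*\|=o(1).$$

It remains to compare $H_{\mathsf K}$ with $\bigoplus_ZP_ZH_ZP_Z$.

Consider an edge of $\mathsf K$ and the first copy $Z$ containing it. By Proposition 6.2(2), at most one of its ends lies in $T(Z)$. If neither does, call the edge *inner*. Otherwise call it the *parent edge* of its end outside $T(Z)$. Each vertex has at most $q$ inner edges. By Proposition 6.2(2) again, it has at most one parent edge.

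Paths made of two inner edges contribute exactly $\bigoplus_ZP_ZH_ZP_Z$. Up to reversal, every other path $v-w-v'$ is of one of two kinds.

- **The edge $vw$ is the parent edge of $w$.** Given $v$, there are at most $q^3$ such paths. Given $v'$, at most one such path uses the parent edge of $v'$. At most one has $wv'$ inner, because two would form a path of length four contradicting Proposition 6.2(2).
- **The edge $wv'$ is the parent edge of $v'$, and $vw$ is inner or the parent edge of $v$.** Given $v'$, there are at most $q$ such paths. Given $v$, there are at most $q(q+1)$.

By the Schur test, each kind has adjacency norm $O(q^{3/2})$. Every coefficient of $H$ has norm $O(q^{1/4}/d^2)$. The total error is therefore $O(q^{-1/4}\log^2q)=o(1)$. ∎

*Proof of Theorem 7.1.* For each $\theta$, choose a matrix $H_\theta$ over $\mathbb C[G]$ within $o(1)$ of $\Psi(b_\theta)$. By (4), $1+H_\theta$ is invertible, and its class in $K_1(C_r^*G)$ is locally constant in $\theta$. Since $b_0=0$, we get $[1+H_1]=0$. We now identify this class.

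Put $h=f_{Lj_0}$. Let $e$ be the uniform probability measure on the lattice points of a fixed box around the identity, dilated by $2^{Lj_0/2}$. Uniform continuity of $f$ gives $eh=h+o(1)$ and $he=h+o(1)$. Also $\|e\|_2,\|h\|_2=O(q^{-2C_2j_0})$.

For $v\in V_{j_0}$ let $\bar v\in G$ be the image of $(1,v)\in X$. Define
$$W\delta_g=|V_{j_0}|^{-1/2}\sum_{v\in V_{j_0}}\delta_{g\bar v},\qquad W_0\delta_g=P_{gX}W\delta_g.$$
Then $W\in\mathbb C[G]$ has norm at most $q^{C_2j_0/2}$. The operator $W_0$ is a contraction, and $\Psi(b_1)=W_0hW_0^*\oplus0$.

Let $R$ be the set of $g$ such that $g\bar v\in T(gX)$ for some $v\in V_{j_0}$. Both $W-W_0$ and $1-W_0^*W_0$ vanish on $\ell^2(G\setminus R)$. The set $R$ meets each coset $gA$ in at most $q^{C_2j_0}$ elements. So for every matrix $u$ over $\mathbb C[A]$,
$$\|1_Ru\|\le q^{C_2j_0/2}\|u\|_2 .$$

Put $x=Wh$ and $y=eW^*$, which are matrices over $\mathbb C[G]$. The estimates above give $x=W_0h+o(1)$ and $y=eW_0^*+o(1)$. Hence
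$$xy=W_0hW_0^*+o(1),\qquad yx=h+o(1).$$
The elements $1+xy$ and $1+yx$ have the same class in $K_1$. By Lemma 3.2,
$$0=[1+H_1]=[1+xy]=[1+yx]=[1+h]=\mu[M].\qquad∎$$

## 8. Proof of Theorem A

Apply Theorem B to Corollary 6.3. We obtain a finite aspherical complex $K_1\supset M$ whose group $P$ contains $G$. All cells of $K_1$ outside $M$ have dimension at most $2$. Put
$$\Gamma=P*_AP,\qquad B\Gamma=K_1\cup_MK_1 .$$

Davis's reflection trick [D, §11.1] gives a closed smooth aspherical manifold whose group $\pi$ retracts onto $\Gamma$, with kernel contained in a countable Coxeter group. Let $\Lambda$ be either $\Gamma$ or $\pi$, and let $\rho\colon\Lambda\to\Gamma$ be the retraction.

**Injectivity fails.** The class $[M]\in K_1(B\Gamma)$ restricts to a generator on an open $n$-cell, so it has infinite order. By the retraction, it also has infinite order in $K_1(B\Lambda)$. Since $C_r^*G\subset C_r^*\Lambda$, Theorem 7.1 shows that its assembly image is zero.

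**Surjectivity fails.** Pulling back the amalgam along $\rho$ gives $\Lambda=\Lambda_1*_{\Lambda_0}\Lambda_2$, with $\Lambda_0=\rho^{-1}(A)$. Coxeter groups are exact [DJ], so $\Lambda_0$ is exact. Its assembly map is therefore injective [H].

Let $\xi\in K_1(B\Lambda_0)$ be the image of $[M]$. Each of $\Lambda_1,\Lambda_2$ contains a copy of $G\supset A$, so $\mu(\xi)$ dies in both. Pimsner's exact sequence [Pim] gives $y\in K_0(C_r^*\Lambda)$ with $\partial y=\mu(\xi)$.

Assembly is compatible with the Mayer–Vietoris sequences [O]. If $my=\mu(\zeta)$ for some $m\ne0$, injectivity for $\Lambda_0$ gives $\partial\zeta=m\xi$. Then $m\xi$ vanishes in $K_1(B\Lambda)$, a contradiction. So no nonzero multiple of $y$ lies in the image of $\mu$.

**Coarse and rough injectivity fail for $\Gamma$.** For torsion-free groups, the rough and coarse assembly maps are the Baum–Connes maps with coefficients $\ell^\infty(\Gamma)$ and $\ell^\infty(\Gamma,\mathcal K)$ respectively [Šp, §10], [Y]. Push $[M]$ forward along
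$$\mathbb C\to\ell^\infty(\Gamma)\to\ell^\infty(\Gamma,\mathcal K).$$
By naturality, both resulting classes have zero assembly image.

Since $B\Gamma$ is finite, $KX_1(\Gamma)=K_1^{lf}(E\Gamma)$. The second class is the fundamental class of the preimage of $M$ in $E\Gamma$. It restricts to a generator on an open $n$-cell. Both classes therefore have infinite order. ∎
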